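\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{leftmargin=*,itemsep=3pt}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}

\title[Convex models for the Martin boundary]{Convex models for the Martin boundary\\ and Bergman kernel variation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
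\keywords{Martin boundary, Green function, Bergman kernel, nodal set, planar graph}

\begin{document}
\begin{abstract}
The gradient of the Martin kernel at a single point embeds the Martin
compactification of an arbitrary plane domain in the sphere. The holes
of the image are convex, and the minimal boundary points are exactly
their extreme points. Hence each component of the Martin boundary is a
point, an arc, or a Jordan curve, and each nonminimal Martin function is
a convex combination of two minimal ones. The embedding is bi-Lipschitz
on the boundary. These results hold for every smooth elliptic operator
of second order that has a Green function, and in this class every
compact convex set occurs as a hole. For a transient nearest-neighbour
chain on a one-ended $3$-connected planar graph, the Martin boundary
embeds in a circle. For the Laplacian, the embedding is the boundary
function that governs Bergman kernel variation. It gives the first
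variation on every Greenian domain and the exact number of zeros of the
kernel on a finitely connected one.
\end{abstract}
\maketitle

\section{Introduction}
One function on the boundary governs the variation of the Bergman kernel
along Green sublevels: the quotient of the kernel by the derivative of
the Green function. Deng, Huang, and Liu \cite{DHL} study it on smooth
domains, where the energy of its harmonic extension is the second
variation of the kernel. We show that this function determines the
boundary point, and that it still does so when all regularity is
dropped. The outcome is a description of the Martin compactification of
an arbitrary plane domain.

Let $D\subset\C$ be any domain, and let
\[
L=\sum a^{ij}\partial_i\partial_j+\sum b^i\partial_i+c
\]
be an elliptic operator with real $C^\infty$ coefficients in $D$.
Nothing is required of $\partial D$, or of the coefficients near it.
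We assume only that $L$ has a positive Green function $G$, normalized
by $L_xG(x,y)=-2\pi\delta_y$. The main example is the Laplacian on a
Greenian domain. Fix $q\in D$ and put
\[
k_y(x)=\frac{G(x,y)}{G(q,y)},\qquad y\in D\setminus\{q\}.
\]
The Martin compactification $D^*=D\cup\M$ is obtained by adjoining the
limits $k_\xi$ of these functions as $y$ leaves every compact set.
A positive solution of $Lu=0$ is minimal if every smaller positive
solution is a multiple of it, and $\xi\in\M$ is minimal if $k_\xi$ is.

Our object is the map
\begin{equation}\label{intro:map}
\Psi(\xi)=\frac{\partial k_\xi}{\partial\bar z}(q)
\quad(\xi\in D^*\setminus\{q\}),\qquad
\Psi(q)=\infty,\qquad \Omega=\Psi(D)\subset\Ch.
\end{equation}
Thus $2\Psi(\xi)$ is the gradient of $k_\xi$ at $q$. For the Laplacian
on a smooth domain, with Bergman kernel $K$ and $g=G(\cdot,q)$,
\begin{equation}\label{intro:quotient}
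\Psi=-\frac\pi2\,\frac{K(\cdot,q)}{g_z}\quad\text{on }\partial D.
\end{equation}
This is $2\pi$ times the boundary function of \cite[Lemma~3.6]{DHL}.

\subsection{The convex model}
For a component $\Gamma$ of $\Ch\setminus D$, let $\M_\Gamma\subset\M$
consist of the limits of sequences in $D$ whose cluster points in $\Ch$
lie in $\Gamma$.

\begin{maintheorem}\label{main:model}
The map $\Psi$ is a homeomorphism of $D^*$ onto $\overline\Omega$.
The components of $\Ch\setminus\Omega$ are compact convex sets
$Q_\Gamma$, one for each component $\Gamma$ of $\Ch\setminus D$, and
\[
\Psi(\M_\Gamma)=\partial Q_\Gamma.
\]
\end{maintheorem}

So the Martin compactification is always a sphere from which at most
countably many open discs with disjoint closures have been removed.
The Martin boundary has topological dimension at most one. Its
components are the sets $\M_\Gamma$, and each is a point, an arc, or a
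Jordan curve. The model also displays the minimal points.

\begin{maintheorem}\label{main:minimal}
A point $\xi\in\M_\Gamma$ is minimal if and only if $\Psi(\xi)$ is an
extreme point of $Q_\Gamma$. Otherwise
$\Psi(\xi)=t\Psi(\alpha)+(1-t)\Psi(\beta)$, where $0<t<1$ and
$[\Psi(\alpha),\Psi(\beta)]$ is a maximal segment of $\partial Q_\Gamma$,
and then
\[
k_\xi=t\,k_\alpha+(1-t)\,k_\beta.
\]
\end{maintheorem}

It follows that the minimal points over each $\Gamma$ form a closed set,
and that all but countably many $\Gamma$ carry at most two of them.
If $D$ is simply connected, $D^*$ is a sphere or a closed disc for every
$L$. Proposition~\ref{prop:realization} shows that every nonempty
compact convex set then occurs as $Q_\Gamma$ for some operator.
In particular, every nonempty closed subset of a circle is a minimal
Martin boundary. We do not determine which models occur for the
Laplacian itself.

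\subsection{Distortion and planar graphs}
The injectivity in Theorem~\ref{main:model} has a linear quantitative
form.

\begin{maintheorem}\label{main:distortion}
For every compact $A\subset D$ there is a constant $C_A$ such that
\begin{equation}\label{intro:lipschitz}
\max_A|k_\xi-k_\eta|\le C_A\,|\Psi(\xi)-\Psi(\eta)|,
\qquad \xi,\eta\in\M.
\end{equation}
For the Laplacian, the quotient $r=k_\xi/k_\eta$ satisfies
\begin{equation}\label{intro:koebe}
|\nabla^2r(x)|\le\frac{C\,|\nabla r(x)|}{\operatorname{dist}(x,\partial D)}
\end{equation}
with an absolute constant $C$.
\end{maintheorem}

When $A$ is a neighbourhood of $q$, the reverse of
\eqref{intro:lipschitz} is an interior gradient estimate. Hence $\Psi$ is
bi-Lipschitz for the Martin metric $\max_A|k_\xi-k_\eta|$, and each
$\M_\Gamma$ has finite length in that metric.

The method also applies to Markov chains. Let $X$ be an infinite,
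locally finite, simple, $3$-connected planar graph. Let $p(x,y)$ be a
transient substochastic kernel that is positive exactly when $x$ and $y$
are adjacent. Choose edges $qa$ and $qb$ that are consecutive at $q$ in
a plane drawing. Normalize the Martin kernels at $q$, put
$\Psi(\xi)=(k_\xi(a),k_\xi(b))$, and let $\M_\Gamma$ be the part of the
Martin boundary over an end $\Gamma$ of $X$.

\begin{maintheorem}\label{main:graph}
The map $\Psi$ embeds the Martin boundary of the chain in $\mathbb R^2$.
Each $\Psi(\M_\Gamma)$ lies on the boundary of its convex hull, and its
extreme points correspond exactly to the minimal points over $\Gamma$.
If $X$ has one end, the Martin boundary is homeomorphic to a closed
subset of a circle.
\end{maintheorem}

No bound on the degrees, uniform ellipticity, or reversibility is
assumed. The theorem covers, for example, every such environment on
$\mathbb Z^2$.

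\subsection{The Bergman kernel}
Now let $L$ be the Laplacian. Write $\omega$ for harmonic measure on
$\M$ at $q$, and put $D_t=\{g>-t\}$ and $K_t=K_{D_t}(q,q)$ for $t\le0$.

\begin{maintheorem}\label{main:bergman}
On every Greenian plane domain,
\begin{equation}\label{intro:variation}
\lim_{t\uparrow0}\frac{K_t-K_0}{t}=-\frac2\pi\int_\M|\Psi|^2\,d\omega.
\end{equation}
If $\Ch\setminus D$ has $n<\infty$ components, none of them a point, then
$K(\cdot,q)$ has exactly $n-2$ zeros when $0\in\overline\Omega$, and
exactly $n-1$ zeros otherwise.
\end{maintheorem}

The condition $0\in\overline\Omega$ says that $q$ is a critical point of
some Green function or Poisson kernel. Corollary~\ref{cor:suita}
expresses the Suita defect of any Greenian domain through the moments
in \eqref{intro:variation}.

\subsection{Earlier work and the proof}
The compactification was introduced by Martin \cite{Martin}. For the
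Laplacian on a simply connected domain it is the compactification by
prime ends. It is the Euclidean closure for bounded nontangentially
accessible and uniform domains \cite{JK,Aikawa}, and it is known under
negative curvature hypotheses \cite{Ancona87}. Ancona \cite{Ancona79}
and Benedicks \cite{Benedicks} showed that a boundary point of a Denjoy
domain carries one or two minimal points. Radial and other special
potentials were treated by Nakai \cite{Nakai} and Murata \cite{Murata}.
For planar triangulations of bounded degree, the Martin boundary was
identified with the circle of a packing or of a square tiling by Angel,
Barlow, Gurel-Gurevich, and Nachmias \cite{ABGN} and by Hutchcroft and
Peres \cite{HP}. Each of these results locates the boundary under a
geometric hypothesis. Our theorems give its structure without any such
hypothesis, but they do not locate it in a prescribed geometry. We know
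of no earlier description valid for all plane domains.

The proof replaces the boundary Harnack principle by planarity. A
quotient of two Green functions has connected superlevel and sublevel
sets, so it has no saddle. Nodal arguments of this kind are classical.
They underlie the Rad\'o--Kneser--Choquet theorem and its elliptic
versions \cite{AN}, Tutte's embedding theorem \cite{Tutte}, and Cheng's
multiplicity bound \cite{Cheng}. The use of $K_{3,3}$ in
Section~\ref{sec:graph} follows van der Holst \cite{vdH}, and the
rescaling in Section~\ref{sec:embedding} is of Zalcman's type
\cite{Zalcman}. What we add is that the absence of a saddle can be put
in a form that survives passage to the Martin boundary. A second nodal
argument, which compares a minimal function with the solutions attached
to one end, gives convexity and the extreme points.

For smooth domains, \eqref{intro:variation} is Hadamard's formula; see
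\cite[Corollary~2.2]{DHL}. Suita and Yamada \cite{SY} found the $n-1$
zeros when $q$ is near the boundary. Gustafsson and Sebbar
\cite[Section~6]{GS} proved the zero count in
Theorem~\ref{main:bergman} for the annulus.

Section~\ref{sec:crossing} contains the nodal lemmas.
Section~\ref{sec:embedding} proves that $\Psi$ is an embedding and
estimates its distortion. Section~\ref{sec:convex} completes
Theorems~\ref{main:model} and~\ref{main:minimal}. Graphs and the Bergman
kernel are treated in Sections~\ref{sec:graph} and~\ref{sec:bergman}.

\section{Crossings of Green quotients}\label{sec:crossing}

\subsection{Potential theory}
Solutions, subsolutions, and supersolutions refer to $L$. A potential
is a nonnegative supersolution with no positive solution below it.
Besides the Harnack and Schauder estimates, we use the following
standard facts; see \cite{Herve,Pinsky} for (a)--(c) and \cite{HW}
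for~(d).
\begin{enumerate}[label=(\alph*)]
\item Each $G(\cdot,y)$ is a potential, and so is a finite sum of
potentials. A subsolution below a potential is nonpositive.
A subsolution $s$ below some solution has a least solution majorant
$H$, and $H-s$ is a potential.
\item The space $D^*$ is compact and metrizable. The functions $k_\xi$,
$\xi\ne q$, are distinct. They depend continuously on $\xi$, with all
derivatives, locally uniformly away from the pole. Every positive
solution $u$ with $u(q)=1$ equals $\int k_\xi\,d\mu(\xi)$ for a unique
probability measure $\mu$ carried by the minimal points. We call $\mu$
the canonical measure of $u$.
\item As $y\to q$, one has $G(q,y)\asymp\log(1/|y-q|)$ and
$|\nabla_xG(q,y)|\asymp1/|y-q|$.
\item A nonzero solution on a connected open set has zeros of finite
order only. At a zero of order $m\ge1$, its leading Taylor term is
$\operatorname{Re}z^m$ in suitable affine coordinates.
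\end{enumerate}

\begin{lemma}[Maximum principle]\label{lem:max}
Let $h$ be a subsolution on an open set $W\subset D$, with
$\limsup h\le0$ at each point of $D\cap\partial W$. If $h$ is bounded
above on $W$ by a potential, then $h\le0$.
\end{lemma}
\begin{proof}
Extend $\max(h,0)$ by zero to $D$ and apply (a).
\end{proof}

\begin{lemma}[Connected level sets]\label{lem:connected}
The set $\{v>u\}$ is connected or empty in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $v$ is a positive multiple of $G(\cdot,y)$, and $u$ is a positive
solution or a positive multiple of $G(\cdot,y')$ with $y'\ne y$.
\item $v$ is a minimal solution and $u$ is a positive solution.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), let $W$ be a component that does not contain $y$.
On $W$ the function $v-u$ is a solution below the potential $v$, and it
vanishes on $D\cap\partial W$. This contradicts Lemma~\ref{lem:max}.

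In case (ii), suppose that $W_1,W_2$ are distinct components. Let $s_i$
equal $v-u$ on $W_i$ and zero elsewhere. It is a nonzero subsolution
with $0\le s_i\le v$. By minimality its least solution majorant is
$c_iv$ with $c_i>0$, so $P_i=c_iv-s_i$ is a potential. At each point one
of $s_1,s_2$ vanishes. Hence $\min(c_1,c_2)\,v\le P_1+P_2$, contrary
to~(a).
\end{proof}

\subsection{Crossings}
Let $\sigma_+,\sigma_-$ be simple polygonal arcs with exactly one common
point, at which $\sigma_-$ passes from one side of $\sigma_+$ to the
other. We call the pair a \emph{crossing} of a continuous function $f$
if $f$ is finite on both arcs and
\begin{equation}\label{eq:crossing}
f>\max_{\sigma_-}f\ \text{ at both ends of }\sigma_+,\qquad
f<\min_{\sigma_+}f\ \text{ at both ends of }\sigma_-.
\end{equation}
The inequalities are strict. A crossing of $f$ is therefore a crossing
of every function uniformly close to $f$ on the two arcs.

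\begin{lemma}[Two examples]\label{lem:examples}
Let $h$ be a nonzero solution near $x_0$ with $h(x_0)=0$ and
$\nabla h(x_0)=0$. Every neighbourhood of $x_0$ contains a crossing of
$h$ such that $h>0$ on $\sigma_+\setminus\{x_0\}$ and $h<0$ on
$\sigma_-\setminus\{x_0\}$. The function $\operatorname{Re}e^z$ on $\C$
also has a crossing.
\end{lemma}
\begin{proof}
By (d), $h=\operatorname{Re}z^m+O(|z|^{m+1})$ with $m\ge2$. Form
$\sigma_+$ from short rays with arguments $0$ and $2\pi/m$, and
$\sigma_-$ from short rays with arguments $\pi/m$ and $3\pi/m$.

For $\operatorname{Re}e^z$, let $\sigma_+$ have vertices
$0,\,-4,\,-4+2\pi i,\,2\pi i$, and let $\sigma_-$ have vertices
$\pi i,\,-3+\pi i,\,-3+3\pi i,\,3\pi i$. The arcs meet only at
$-3+2\pi i$. The function equals $1$ at the ends of $\sigma_+$ and $-1$
at the ends of $\sigma_-$. Its minimum on $\sigma_+$ is $-e^{-4}$, and
its maximum on $\sigma_-$ is $e^{-3}$.
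\end{proof}

\begin{lemma}[Separation]\label{lem:separation}
Let $f:D\to[-\infty,\infty]$ be continuous with a crossing, and put
$a=\min_{\sigma_+}f$ and $b=\max_{\sigma_-}f$. If $\{f>b\}$ is
connected, there is a closed path $\gamma\subset\{f\ge a\}$ such that the
ends of $\sigma_-$ lie in different components of $\Ch\setminus\gamma$.
\end{lemma}
\begin{proof}
The arcs meet, so $a\le b$. Close $\sigma_+$ by a polygonal path in
$\{f>b\}$. This path misses $\sigma_-$. Thus $\sigma_-$ crosses the
resulting closed path exactly once, and the winding numbers about its
two ends differ by one.
\end{proof}

\begin{proposition}[Green quotients]\label{prop:nocrossing}
For distinct $y,y'\in D$, the quotient $G(\cdot,y)/G(\cdot,y')$ has no
crossing in $D\setminus\{y,y'\}$.
\end{proposition}
\begin{proof}
Call the quotient $f$. For a crossing we would have $0<a\le b<\infty$.
Both $\{f>b\}$ and $\{f<a\}$ are connected by
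Lemma~\ref{lem:connected}(i). The second set contains the ends of
$\sigma_-$ and misses the path $\gamma$ of Lemma~\ref{lem:separation}.
This is a contradiction.
\end{proof}

\section{The embedding and its distortion}\label{sec:embedding}

\subsection{Injectivity}

\begin{proposition}[No critical points]\label{prop:critical}
For distinct $\xi,\eta\in D^*\setminus\{q\}$, the quotient
$r=k_\xi/k_\eta$ has no critical point in $D\setminus\{\xi,\eta\}$.
\end{proposition}
\begin{proof}
Suppose that $\nabla r(x_0)=0$, and put $h=k_\xi-r(x_0)k_\eta$. This
solution vanishes with its gradient at $x_0$. It is not identically
zero, because $k_\xi\ne k_\eta$ and both equal $1$ at $q$. Since
$r-r(x_0)$ has the sign of $h$, Lemma~\ref{lem:examples} gives a crossing
of $r$ near $x_0$.

Choose $y_n\to\xi$ and $y_n'\to\eta$ in $D$. The quotients
$k_{y_n}/k_{y_n'}$ converge to $r$ uniformly near $x_0$, so they have a
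crossing for large $n$. This contradicts
Proposition~\ref{prop:nocrossing}.
\end{proof}

\begin{corollary}[Embedding]\label{cor:embedding}
The map $\Psi$ is a homeomorphism of $D^*$ onto $\overline\Omega$.
The set $\Omega$ is a domain containing $\infty$, and
$\Psi(\M)=\partial\Omega$.
\end{corollary}
\begin{proof}
Continuity follows from (b) and (c). For distinct $\xi,\eta\ne q$,
\[
\Psi(\xi)-\Psi(\eta)=\partial_{\bar z}(k_\xi/k_\eta)(q)\ne0
\]
by Proposition~\ref{prop:critical}. Thus $\Psi$ is a continuous injection
of a compact space. Invariance of domain makes $\Omega$ open, and $D$ is
dense in $D^*$.
\end{proof}

\subsection{The distortion estimate}

\begin{proposition}[Local distortion]\label{prop:local}
Let $B=B(x_0,3\varrho)\subset D$. There is a constant $C$, depending only
on $B$ and on the restriction of $L$ to $B$, such that
\[
|\nabla^2r|\le C|\nabla r|\quad\text{on }B(x_0,\varrho)
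\]
for every quotient $r=G(\cdot,y)/G(\cdot,y')$ with distinct
$y,y'\in D\setminus B$.
\end{proposition}
\begin{proof}
The base point in Proposition~\ref{prop:critical} is arbitrary, so these
quotients have no critical points in $B$. Put $B'=B(x_0,2\varrho)$, and
let $d$ be the distance to $\partial B'$. If the assertion fails, there
are such quotients $r_n$, for operators that agree with $L$ on $B$ and
possibly on different domains, with
\[
M_n=\max_{\overline{B'}}\,d\,\frac{|\nabla^2r_n|}{|\nabla r_n|}
\longrightarrow\infty.
\]
Let the maximum be attained at $x_n$, put $\varepsilon_n=d(x_n)/M_n$, and
define
\[
u_n(z)=\frac{r_n(x_n+\varepsilon_nz)-r_n(x_n)}
{\varepsilon_n|\nabla r_n(x_n)|}.
\]
Then $u_n(0)=0$ and $|\nabla u_n(0)|=|\nabla^2u_n(0)|=1$. On
$|z|\le M_n/2$ we have $|\nabla^2u_n|\le2|\nabla u_n|$, and therefore
$|\nabla u_n|\le e^{2|z|}$.

The quotient $r_n$ solves
\[
\sum a^{ij}\partial_i\partial_jr_n+\sum\beta_n^i\partial_ir_n=0,
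\qquad
\beta_n^i=b^i+2\sum_ja^{ij}\partial_j\log G(\cdot,y_n').
\]
The Harnack and Schauder estimates bound $\beta_n$ in $C^1(B')$,
uniformly in $n$. After rescaling, the first-order coefficients acquire
the factor $\varepsilon_n\to0$. A subsequence of $u_n$ thus converges in
$C^2_{\rm loc}(\C)$ to a function $u$, which is harmonic after a linear
change of variables. It satisfies $|u_{zz}|\le C'|u_z|$ on $\C$, and
$u_{zz}(0)\ne0$.

By Liouville's theorem, $u_{zz}/u_z$ is a nonzero constant. In suitable
affine coordinates, $u$ is therefore $\operatorname{Re}e^z$ plus a
constant. Lemma~\ref{lem:examples} gives a crossing of $u$, hence of
$u_n$ and of $r_n$ for large $n$. This contradicts
Proposition~\ref{prop:nocrossing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:distortion}]
Let $\xi\ne\eta$ in $\M$. By (b), the estimate of
Proposition~\ref{prop:local} passes to $r=k_\xi/k_\eta$. For the
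Laplacian, translation and scaling give \eqref{intro:koebe}.

In general, the estimate bounds $\nabla\log|\nabla r|$ locally in $D$,
uniformly in $\xi$ and $\eta$. On each compact set, $|\nabla r|$ is thus
comparable to $|\nabla r(q)|=2|\Psi(\xi)-\Psi(\eta)|$. Integrating from
$q$, where $r=1$, bounds $|r-1|$ on $A$ by a multiple of
$|\Psi(\xi)-\Psi(\eta)|$. Finally, $k_\xi-k_\eta=k_\eta(r-1)$, and
$k_\eta$ is bounded on $A$ by Harnack's inequality.
\end{proof}

\section{Convexity and minimal points}\label{sec:convex}
The ends of a domain in the sphere are the components of its complement,
and a homeomorphism induces a bijection of ends. Thus $\Psi$ assigns to
each $\Gamma$ a component $Q_\Gamma$ of $\Ch\setminus\Omega$. A sequence
in $D$ clusters only in $\Gamma$ exactly when its image clusters only in
$Q_\Gamma$. Corollary~\ref{cor:embedding} gives
\begin{equation}\label{eq:ends}
\Psi(\M_\Gamma)=Q_\Gamma\cap\overline\Omega=\partial Q_\Gamma.
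\end{equation}
In particular, the sets $\M_\Gamma$ are compact and partition $\M$.
Let $\HH_\Gamma$ be the set of solutions $\int k_\xi\,d\mu(\xi)$, where
$\mu$ is any probability measure on $\M_\Gamma$. For such a solution $u$,
\begin{equation}\label{eq:barycenter}
u(q)=1,\qquad u_{\bar z}(q)=\int\Psi\,d\mu.
\end{equation}

\subsection{Solutions attached to one end}

\begin{lemma}[Localization]\label{lem:local}
Let $\gamma\subset D$ be compact, and let $V$ be a component of
$\Ch\setminus\gamma$. There is a potential $P$ such that $k_\xi\le P$ on
$V\cap D$ whenever $\xi\in\M$ is a limit of points of $D\setminus V$.
If $\Gamma\not\subset V$, then $u\le P$ on $V\cap D$ for every
$u\in\HH_\Gamma$.
\end{lemma}
\begin{proof}
Harnack's inequality gives $k_\xi\le C_1$ on $\gamma$ for all $\xi\in\M$.
Let $P$ be a multiple of a Green function with $P\ge C_1+1$ on $\gamma$.
If $y_n\to\xi$ and $y_n\notin V$, then $k_{y_n}\le P$ on $\gamma$ for
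large $n$. Apply Lemma~\ref{lem:max} to $k_{y_n}-P$ on $V\cap D$, and let
$n\to\infty$.

If $\Gamma\not\subset V$, then $\Gamma$ misses $\overline V$. The first
assertion applies to every $\xi\in\M_\Gamma$, and we integrate.
\end{proof}

\begin{lemma}[Support]\label{lem:support}
The canonical measure of any $u\in\HH_\Gamma$ is carried by $\M_\Gamma$.
\end{lemma}
\begin{proof}
Let $\gamma\subset D$ be a Jordan curve with sides $V$ and
$V'\supset\Gamma$. Let $\M_V$ and $\M_{V'}$ be the parts of $\M$ in the
closures of $V\cap D$ and $V'\cap D$. These closed sets cover $\M$.
They are disjoint, since by Lemma~\ref{lem:local} the function $k_\xi$
of a common point would lie below a sum of two potentials.

Let $\mu$ be the canonical measure of $u$, and put
$u_V=\int_{\M_V}k_\eta\,d\mu(\eta)$. Lemma~\ref{lem:local} bounds $u_V$
by a potential on $V'\cap D$. It also bounds $u$, hence $u_V$, by a
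potential on $V\cap D$. Thus $u_V=0$ and $\mu(\M_V)=0$.

Any other component of $\Ch\setminus D$ is separated from $\Gamma$ by
such a curve. So each point of $\M\setminus\M_\Gamma$ has a
neighbourhood of measure zero.
\end{proof}

\begin{lemma}[Rigidity of the first jet]\label{lem:rigidity}
Let $u\in\HH_\Gamma$. Let $v$ be a minimal solution, or $v=k_y$ with
$y\in D\setminus\{q\}$. If $u$ and $v$ have the same value and gradient
at $q$, then $u=v$. In particular, the second case cannot occur.
\end{lemma}
\begin{proof}
Suppose that $h=v-u$ is not identically zero. Lemma~\ref{lem:examples}
gives a crossing of $h$ at $q$ with $a=b=0$. The set $\{h>0\}$ is
connected by Lemma~\ref{lem:connected}. Lemma~\ref{lem:separation} then
gives a closed path $\gamma\subset\{h\ge0\}$ and two components of
$\Ch\setminus\gamma$, each containing a point of $D$ where $h<0$.

One of these components, say $V$, does not contain $\Gamma$. The function
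$-h$ is a subsolution and is nonpositive on $\gamma$. On $V\cap D$ it
satisfies $-h\le u\le P$, by Lemma~\ref{lem:local}. Lemma~\ref{lem:max}
gives $h\ge0$ on $V\cap D$, a contradiction.
\end{proof}

\subsection{The convex model}

\begin{proof}[Proof of Theorem~\ref{main:model}]
After Corollary~\ref{cor:embedding} and \eqref{eq:ends}, only convexity
remains. Let $Q'$ be the convex hull of $\partial Q_\Gamma$. By
\eqref{eq:barycenter}, every point of $Q'$ equals $u_{\bar z}(q)$ for
some $u\in\HH_\Gamma$. Lemma~\ref{lem:rigidity} shows that no such point
is $\Psi(y)$ with $y\in D$.

Hence $Q'$ is a connected subset of $\Ch\setminus\Omega$ that meets
$Q_\Gamma$, and so $Q'\subset Q_\Gamma$. The reverse inclusion holds
because a compact plane set lies in the convex hull of its boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:minimal}]
Let $\xi\in\M_\Gamma$, and let $\mu$ be the canonical measure of $k_\xi$.
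By Lemma~\ref{lem:support} and \eqref{eq:barycenter}, $\Psi(\xi)$ is the
barycenter of the measure $\Psi_*\mu$ on $Q_\Gamma$. If $\Psi(\xi)$ is
extreme, then $\Psi_*\mu$ is the point mass there. Injectivity gives
$\mu=\delta_\xi$, so $\xi$ is minimal.

If $\Psi(\xi)$ is not extreme, it is a convex combination of extreme
points $\Psi(\alpha_j)$, with $\alpha_j\in\M_\Gamma\setminus\{\xi\}$.
The same combination $u$ of the functions $k_{\alpha_j}$ has the value
and gradient of $k_\xi$ at $q$. If $\xi$ were minimal,
Lemma~\ref{lem:rigidity} would give $k_\xi=u$. Minimality would then give
$k_{\alpha_j}=k_\xi$, which is false.

Finally, a nonextreme boundary point is interior to a maximal segment
$[\Psi(\alpha),\Psi(\beta)]$ of $\partial Q_\Gamma$. This segment is a
face of $Q_\Gamma$, so it carries $\Psi_*\mu$. Its only extreme points
are its ends, and $\mu$ is carried by minimal points. Hence
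$\mu=t\delta_\alpha+(1-t)\delta_\beta$, with $t$ determined by
$\Psi(\xi)$.
\end{proof}

\subsection{Realization}

\begin{proposition}[Every convex set occurs]\label{prop:realization}
For every nonempty compact convex set $Q\subset\C$, there is an operator
$L$ on the unit disc, with $q=0$, such that $\Omega=\Ch\setminus Q$.
\end{proposition}
\begin{proof}
Write $Q$ as the intersection of countably many closed discs
$|\zeta-c_j|\le\rho_j$. Let $\chi$ be smooth and convex, with $\chi=0$ on
$(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. For sufficiently small
$\varepsilon_j>0$, the function
\[
\phi(\zeta)=\sum_j\varepsilon_j\,\chi\bigl(|\zeta-c_j|^2-\rho_j^2\bigr)
\]
is smooth and proper. It vanishes exactly on $Q$, and its Hessian is
positive definite off $Q$. The Hessian of $-\log\phi$ is therefore
negative in the direction orthogonal to $\nabla\phi$. So near each point
of $\C\setminus Q$, some elliptic operator
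$\sum\alpha^{ij}\partial_i\partial_j$ is negative on $-\log\phi$.

For the Laplacian on the unit disc, $g_0=\log(1/|z|)$ and
$g_0\Psi_0=\frac12(\bar z^{-1}-z)$. Choose a diffeomorphism $\Theta$ of
the punctured disc onto $\C\setminus Q$ that equals $\Psi_0$ near $0$.
Choose also a positive smooth function $g$ on the punctured disc that
equals $g_0$ near $0$. There the operator $f\mapsto g^{-1}\Delta(gf)$
annihilates $1$ and $\Theta$. In the coordinate $\zeta=\Theta(z)$, it
thus has the form $\sum\alpha^{ij}\partial_i\partial_j$ for large
$|\zeta|$.

By a partition of unity, extend it to an elliptic operator $T$ of the
same form on $\C\setminus Q$, with $T(-\log\phi)<0$ on $\{0<\phi\le1\}$.
Define $L^*u=g\,T(u/g)$, and let $L$ be its formal adjoint in the
variable $z$. Both operators are the Laplacian near $0$. Since
$L^*g=-2\pi\delta_0$, the operator $L$ has a Green function, and
$G(0,\cdot)\le g$.

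We claim that a real solution of $L^*u=0$ on the disc with $|u|\le Cg$
is zero. Indeed, $f=u/g$ is a bounded solution of $Tf=0$ that tends to
zero as $\zeta\to\infty$. The maximum principle gives
\[
f\le\max_{\{\phi=1\}}f-\varepsilon\log\phi
\quad\text{on }\{0<\phi\le1\}
\]
for every $\varepsilon>0$. A positive supremum of $f$ would therefore be
attained, contrary to the strong maximum principle. The same argument
applies to $-f$.

The claim applied to $g-G(0,\cdot)$ gives $G(0,\cdot)=g$. The functions
$g\Psi$ and $g\Theta$ solve $L^*u=0$ off the origin. Both have singular
part $1/(2\bar z)$, and both are $O(g)$ away from $0$. Applying the claim
to the real and imaginary parts of their difference gives $\Psi=\Theta$.
\end{proof}

\section{Planar graphs}\label{sec:graph}
We use the setting of Theorem~\ref{main:graph}. Solutions are now the
$p$-harmonic functions. The Riesz decomposition and Martin's
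representation hold for the chain \cite{Woess}. The proofs of
Lemmas~\ref{lem:max}, \ref{lem:connected}, \ref{lem:local},
and~\ref{lem:support} use only these facts and Harnack's inequality.
They carry over with a finite vertex set in place of $\gamma$. The side
$V'$ becomes the component of its complement that contains the end, and
$V$ becomes the union of the other components. The sets $\M_\Gamma$ are
compact, being intersections of the closed sets $\M_{V'}$. Only the
crossings need a replacement.

\begin{lemma}[Tripods]\label{lem:tripod}
Let $h$ be a nonzero function on $X$ that vanishes at $q,a,b$.
There are disjoint finite paths $T_1,T_2,T_3\subset\{h=0\}$, starting at
$q,a,b$, whose last vertices $z_i$ each have a neighbour where $h\ne0$.
Moreover, $X\setminus\bigcup T_i$ does not contain two disjoint connected
sets that both contain a neighbour of each $z_i$.
\end{lemma}
\begin{proof}
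Choose $x$ with $h(x)\ne0$. Menger's theorem gives paths from $q,a,b$ to
$x$ that are disjoint except at $x$. Let $T_i$ be their maximal initial
segments in $\{h=0\}$.

Two sets as in the last assertion could be taken finite. Add a new
vertex $o$ adjacent to $q,a,b$. Since $qa$ and $qb$ are consecutive at
$q$, every finite subgraph remains planar. But $o$ and the two sets,
together with $T_1,T_2,T_3$, would form a $K_{3,3}$ minor.
\end{proof}

If $h$ is harmonic at $z_i$, then $z_i$ has neighbours $z_i^+$ and
$z_i^-$ with $h(z_i^+)>0>h(z_i^-)$.

\begin{proof}[Proof of Theorem~\ref{main:graph}]
Suppose that $\xi\ne\eta$ in $\M$ and $\Psi(\xi)=\Psi(\eta)$. Apply
Lemma~\ref{lem:tripod} to $h=k_\xi-k_\eta$. The quotient
$r=k_\xi/k_\eta$ equals $1$ on the paths $T_i$. For some $\delta\in(0,1)$,
it satisfies $r(z_i^+)>1+\delta$ and $r(z_i^-)<1-\del{}ta$ for all $i$.

Take $y_n\to\xi$ and $y_n'\to\eta$, and put $r_n=k_{y_n}/k_{y_n'}$. For
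large $n$, the sets $\{r_n>1+\delta\}$ and $\{r_n<1-\delta\}$ miss the
paths and contain the vertices $z_i^+$ and $z_i^-$, respectively. They
are connected by Lemma~\ref{lem:connected}(i). This contradicts
Lemma~\ref{lem:tripod}, so $\Psi$ embeds the compact space $\M$.

Next we prove the analogue of Lemma~\ref{lem:rigidity}. Let
$u\in\HH_\Gamma$, and let $v$ be minimal or equal to $k_y$. Suppose that
$h=v-u$ is nonzero and vanishes at $q,a,b$. If $v=k_y$, then $y$ is none
of the $z_i$. Otherwise $h(y)=0$, and $\{h>0\}$ would be empty, since
each of its components contains $y$. But the other two vertices $z_j$
have neighbours in that set. Thus all six neighbours $z_i^\pm$ exist.

By Lemma~\ref{lem:connected}, the vertices $z_i^+$ lie in a finite
connected set $S_+\subset\{h>0\}$. Put $S=S_+\cup\bigcup T_i$, so that
$h\ge0$ on $S$. Lemmas~\ref{lem:local} and~\ref{lem:max} give $h\ge0$ on
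every component of $X\setminus S$ that does not contain the end $\Gamma$.
All three vertices $z_i^-$ therefore lie in the one remaining component.
This again contradicts Lemma~\ref{lem:tripod}. Hence $u=v$ whenever they
agree at $q,a,b$.

Let $Q_\Gamma$ be the convex hull of $\Psi(\M_\Gamma)$. Taking $v=k_y$
shows that $\Psi(y)\notin Q_\Gamma$ for every vertex $y$. Each point of
$\Psi(\M_\Gamma)$ is a limit of such points, so it lies in
$\partial Q_\Gamma$. The first two paragraphs of the proof of
Theorem~\ref{main:minimal} now identify the minimal points. Finally,
$\partial Q_\Gamma$ is a point, a segment, or a Jordan curve, and each of
these embeds in a circle.
\end{proof}

\section{The Bergman kernel}\label{sec:bergman}
In this section $L$ is the Laplacian. Schiffer's identity
$K=-\frac2\pi G_{z\bar w}$ holds on every Greenian domain by exhaustion.
Put $F(z)=G_{\bar w}(z,q)$. The symmetry of $G$ gives
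\begin{equation}\label{eq:F}
F=g\Psi,\qquad F_z=-\frac\pi2K(\cdot,q).
\end{equation}
On a smooth boundary both $F$ and $g$ vanish, so $F_z/g_z=\Psi$ there.
This is \eqref{intro:quotient}.

\subsection{The first variation}

\begin{proof}[Proof of \eqref{intro:variation}]
Let $Z_s$ be Brownian motion started at $z$ and killed on leaving $D$.
As $s$ tends to the lifetime, almost surely $g(Z_s)\to0$ and $Z_s$
converges in $D^*$. The limit has law $k_\xi(z)\,d\omega(\xi)$; see
\cite{Doob}.

For $t<0$, the set $D_t$ is connected by Lemma~\ref{lem:connected}.
Let $G_t$ be its Green function and $\tau_t$ its exit time. Then $\tau_t$
precedes the lifetime and increases to it as $t\uparrow0$. Moreover,
$g(Z_{\tau_t})=-t$. The strong Markov property gives
\[
G(z,w)-G_t(z,w)=\mathbb E_z\,G(Z_{\tau_t},w),\qquad z,w\in D_t.
\]
Differentiate in $\bar w$ at $q$, which Harnack's inequality permits.
By \eqref{eq:F},
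\[
\partial_{\bar w}(G-G_t)(z,q)=-t\,U_t(z),\qquad
U_t(z)=\mathbb E_z\,\Psi(Z_{\tau_t}).
\]
Differentiating in $z$ at $q$ gives
$\frac\pi2(K_t-K_0)=-t\,\partial_zU_t(q)$.

The map $\Psi$ is bounded and continuous near $\M$. Hence the harmonic
functions $U_t$ converge boundedly to
$\int\Psi(\xi)k_\xi\,d\omega(\xi)$, and their derivatives at $q$ converge
as well. Since $\partial_zk_\xi(q)=\overline{\Psi(\xi)}$, we obtain
$\partial_zU_t(q)\to\int|\Psi|^2\,d\omega$.
\end{proof}

Define $c_D(q)$ by $g(z)=-\log|z-q|-\log c_D(q)+o(1)$. Let $m_t$ be the
moment $\int|\Psi|^2\,d\omega$ for the domain $D_t$.

\begin{corollary}[Suita defect]\label{cor:suita}
On every Greenian plane domain, $m_t\le\pi K_t$ and
\[
\log\frac{\pi K(q,q)}{c_D(q)^2}
=2\int_{-\infty}^0\Bigl(1-\frac{m_t}{\pi K_t}\Bigr)\,dt.
\]
Equality $m_0=\pi K(q,q)$ holds exactly when $D$ is conformally
equivalent to a disc less a relatively closed polar set.
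\end{corollary}
\begin{proof}
The function $\mathcal F(t)=\log(\pi e^{2t}K_t/c_D(q)^2)$ is convex and
nondecreasing \cite[Corollary~5.9]{DHL}. It vanishes for very negative
$t$, where $D_t$ is simply connected. Applying \eqref{intro:variation} to
$D_t$ shows that its left derivative is $2-2m_t/(\pi K_t)$. This gives
the inequality and the integral formula.

The left derivative at $0$ vanishes exactly when $\mathcal F\equiv0$,
that is, when $\pi K(q,q)=c_D(q)^2$. By the theorem of Guan and Zhou
\cite{GZ}, this equality characterizes the stated domains.
\end{proof}

\subsection{The number of zeros}

\begin{proof}[Proof of the zero count in Theorem~\ref{main:bergman}]
By conformal invariance, we may assume that $D$ is bounded by $n$
analytic curves. Then $D^*=\overline D$, and $\Psi$ maps each boundary
curve homeomorphically onto some $\partial Q_\Gamma$. Near $q$,
\[
\Psi(z)\sim\frac{z-q}{2|z-q|^2\log(1/|z-q|)},
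\]
so $\Psi$ reverses orientation. The positively oriented boundary curves
therefore traverse the convex curves counterclockwise. For
$\zeta\notin\partial\Omega$, the total winding number $\nu(\zeta)$ of
$\Psi(\partial D)$ about $\zeta$ is $0$ if $\zeta\in\Omega$ and $1$
otherwise.

The function $(z-q)g_z$ is holomorphic on $\overline D$. It has $n-1$
zeros in $D$ and none on $\partial D$ \cite[Lemma~7.1]{DHL}. The quotient
$H=F_z/g_z$ equals $\Psi$ on $\partial D$. By the argument principle, for
$\zeta\notin\partial\Omega$ the holomorphic function
\[
J_\zeta(z)=(z-q)(F_z-\zeta g_z)
\]
has $n-1+\nu(\zeta)$ zeros in $D$. If $K(\cdot,q)$ has $N$ zeros, then
$J_0$ has $N+1$. This proves the count when $0\notin\partial\Omega$.

It remains to treat $0\in\partial\Omega$. The tangential derivative of
$\Psi$ vanishes nowhere on $\partial D$. Indeed, if it vanished at $\xi$,
then \eqref{intro:lipschitz} would force the tangential derivative of the
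normalized Poisson kernel $k_\xi(x)$ to vanish for all $x\in D$. But that
derivative has a singularity of second order at $\xi$.

Thus $H$ is conformal near $\partial D$. It preserves orientation, so it
maps an inner collar of $\partial D$ into the interiors of the sets
$Q_\Gamma$. For $\zeta\in\Omega$, the $n-1$ zeros of $J_\zeta$ stay
outside this collar. Letting $\zeta\to0$ in $\Omega$ and applying
Hurwitz's theorem gives $N+1=n-1$.
\end{proof}

\begin{remark}
On a smooth domain, let $u$ be the harmonic extension of $\Psi/(2\pi)$.
Stokes' theorem and Theorem~\ref{main:model} give
$\|u_z\|_2^2-\|u_{\bar z}\|_2^2=(2\pi)^{-2}\sum_\Gamma|Q_\Gamma|$, where
$|Q_\Gamma|$ denotes area. The second variation formula of
\cite[Corollary~2.2]{DHL} becomes
\[
\frac{d^2K_t}{dt^2}\Big|_{t=0}
=\frac4{\pi^2}\sum_\Gamma|Q_\Gamma|+32\,\|u_{\bar z}\|_2^2.
\]
The area of the convex holes is thus a lower bound for the second
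variation, up to the factor $4/\pi^2$.
\end{remark}

\section*{Disclosure of assistance}
The proofs and the text were produced by an AI language model.

\end{document}
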